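# Uniqueness for the Lane–Emden problem with integer exponent on symmetric convex domains in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta u=u^p$ has at most one positive solution with zero boundary values on any bounded, centrally symmetric convex domain of $\mathbb R^n$, for every integer $p\ge2$. This establishes the uniqueness conjecture for these domains when $n=3$, $p=2,3,4$, and when $n=4,5$, $p=2$. The proof also covers mass terms, Lane–Emden systems and powers of the Laplacian. It represents a solution as a random tree of Brownian bridges and compares two such trees by optimal coupling.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be bounded, open and convex, let $\lambda\ge0$, and consider
$$-\Delta u+\lambda u=u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
A conjecture going back to Gidas–Ni–Nirenberg [GNN] and Dancer [Dan] asserts that, for $\lambda=0$ and subcritical $p>1$, problem (1) has exactly one solution. It holds in balls [GNN], where it also holds for $\lambda>0$ [Kw].

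**The plane.** Uniqueness was proved for doubly symmetric domains in [Dan, DGP], and among least-energy solutions by Lin [Lin]. The sharp quantization of Thizy [Th] and De Marchis–Grossi–Ianni–Pacella [DGIP1], with the bounds of Kamburov–Sirakov [KS], led to uniqueness for large $p$ [DGIP2]. The planar conjecture was recently settled in [A] for smooth domains, and by Bartolucci–Cosentino–Dutta–Thizy [BCDT] for all convex domains.

**Dimensions $n\ge3$.** To my knowledge, all previous results beyond the ball are perturbative. They treat $p$ close to $1$ [Lin, DGP], $p$ close to the critical exponent [Gr, LWZ], or domains close to a ball [Zou]. They do not decide, for instance, whether $-\Delta u=u^3$ has a unique positive solution in a general box or ellipsoid of $\mathbb R^3$, even among least-energy solutions.

Call $\Omega$ *balanced* if its isometries have exactly one common fixed point. Every centrally symmetric domain is balanced, and so is a regular simplex. We assume neither a reflection symmetry nor any smoothness of the boundary.

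**Theorem 1.** *Let $\Omega\subset\mathbb R^n$ be bounded, convex and balanced. Let $\lambda\ge0$ and let $p\ge2$ be an integer. Then (1) has at most one solution in $C^2(\Omega)\cap C(\overline\Omega)$. In particular it has exactly one if $n=3$ and $p\in\{2,3,4\}$, or if $n\in\{4,5\}$ and $p=2$.*

Existence in these cases follows from the usual minimization. Consequently every positive solution is the ground state, has Morse index one, and has all the symmetries of $\Omega$. The extremal of the embedding $H^1_0(\Omega)\subset L^{p+1}(\Omega)$ is unique up to a scalar factor.

We prove a more general statement. Let $\mathsf G=(-\Delta+\lambda)^{-s}$ be the spectral power of the Dirichlet operator.

**Theorem 2.** *Let $\Omega$ be bounded, convex and balanced. Let $\lambda\ge0$ and $s>1/2$, and let $p,q\ge1$ be integers with $pq>1$. Then there is at most one pair of bounded positive functions satisfying*
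$$u=\mathsf G(v^p),\qquad v=\mathsf G(u^q). \tag{2}$$

Theorem 1 follows by taking $s=1$, $p=q$ and $u=v$. Theorem 2 also covers the Lane–Emden system and the polyharmonic equation with Navier conditions.

These theorems do not settle the full conjecture. The proof uses both the integrality of the exponents and the balance of the domain, and it does not give nondegeneracy.

**Method and credit.** Writing $\mathsf G$ as a mixture of heat kernels turns a solution into a random field on a tree. Each vertex carries a point of $\Omega$ and each edge carries a time $\tau$. This is the classical correspondence between fixed points and Markov fields on trees [Za]; see also [LZ].

For fixed times, the points interact through a convex potential, so their law is determined by the times. Here we adapt the coupling idea of Funaki–Spohn [FS].

Once the points are integrated out, the variables $\log\tau$ also interact through a convex potential. This rests on the inequality behind the B-theorem of Cordero-Erausquin–Fradelizi–Maurey [CFM]. That theorem was applied to Gaussian mixtures in [ENT], and related variance estimates under general symmetries appear in [BC]. A second coupling then determines the law of the times. We pass from finite graphs to the tree by periodic approximation, as in Bowen [Bo].

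**Conventions.** Put the centroid of $\Omega$ at $0$. The isometry group $\mathcal G\subset O(n)$ of $\Omega$ then fixes no nonzero vector. We always write $\tau=e^\sigma$, $\tilde\tau=e^{\tilde\sigma}$, and so on. Set $d=\operatorname{diam}\Omega$.

## 2. The heat kernel

Let $P_\tau(x,y)$ be the Dirichlet heat kernel of $\Omega$, and let $g_\tau(z)=(4\pi\tau)^{-n/2}e^{-|z|^2/4\tau}$. Let $\mu>0$ and $\varphi>0$ be the first Dirichlet eigenvalue and eigenfunction. For $X=(x,y)\in\Omega^2$ put
$$S_\tau(X)=\tau\,\partial_\tau\log P_\tau(X).$$
Gradients of kernels are taken in $X$. We use four standard facts.

**(P1)** The kernel is symmetric, positive, smooth in $(\tau,X)$ and real analytic in $X$. It extends continuously by zero outside $\Omega^2$, and $P_\tau(x,y)\le g_\tau(x-y)$.

**(P2)** We have $P_\tau(x,y)=g_\tau(x-y)e^{\ell_\tau(x,y)}$, where $e^{\ell_\tau}$ is the probability that the Brownian bridge from $x$ to $y$ stays in $\Omega$. The function $\ell_\tau\le0$ is concave, by Prékopa's theorem; see [BL]. As $k=2^j\to\infty$,
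$$P^{(k)}_\tau(x,y):=\int_{\Omega^{k-1}}\prod_{i=1}^k g_{\tau/k}(y_i-y_{i-1})\,dy_1\cdots dy_{k-1}\ \downarrow\ P_\tau(x,y),$$
where $y_0=x$ and $y_k=y$.

**(P3)** For $\tau\ge\varepsilon>0$,
$$c_\varepsilon\le \frac{P_\tau(x,y)}{e^{-\mu\tau}\varphi(x)\varphi(y)}\le C_\varepsilon .$$
This is intrinsic ultracontractivity of bounded Lipschitz domains [DS].

**(P4)** We have $|\partial_\tau^2P_\tau(x,y)|\le C\tau^{-2}g_{C\tau}(x-y)$ [Dav].

**Lemma 3.**

(a) *The function $\log P_\tau$ is strictly concave on $\Omega^2$.*

(b) *For $\tau\ge\varepsilon$ we have $|S_\tau|\le C_\varepsilon\tau$.*

(c) *For all $\tau>0$,*
$$\int_{\Omega^2}|\nabla P_\tau|\le C\tau^{-1/2}e^{-\mu\tau/2},\qquad \int_{\Omega^2}(1+S_\tau^2)P_\tau\le Ce^{-\mu\tau/2}.$$

(d) *There is $r>0$ such that $r|\nabla\ell_\tau(X)|\le C(1+\tau)-X\cdot\nabla\ell_\tau(X)$.*

*Proof.* (a) Concavity follows from (P2). If $\log P_\tau$ were affine on a segment, then by analyticity it would be affine on the whole chord containing that segment. But it tends to $-\infty$ at the ends of the chord.

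(b) For $\tau\ge3\varepsilon$,
$$\partial_\tau P_\tau(x,y)=\big\langle P_\varepsilon(x,\cdot),\,\Delta e^{(\tau-2\varepsilon)\Delta}P_\varepsilon(y,\cdot)\big\rangle_{L^2}.$$
By the spectral theorem and (P3), this is at most $C_\varepsilon e^{-\mu\tau}\varphi(x)\varphi(y)$ in absolute value. Now use the lower bound in (P3).

(c) By log-concavity, $\int|\partial_{x_i}P_\tau|\,dx_i=2\max_{x_i}P_\tau$. Integrate in the other variables, using (P1) for $\tau\le1$ and (P3) for $\tau\ge1$. This gives the first bound.

For $\tau\ge1$ the second bound follows from (b) and (P3). For $\tau\le1$, put $f(t)=P_{t\tau}(x,y)$ on $[1/2,3/2]$. By (P1) and (P4), both $f$ and $|f''|$ are at most $A:=Cg_{C\tau}(x-y)$. Apply
$$0\le f(1)\pm hf'(1)+Ah^2/2\qquad\text{with } h=\tfrac12\sqrt{f(1)/A}.$$
This gives $S_\tau^2P_\tau=f'(1)^2/f(1)\le6A$, and we integrate.

(d) Choose $r$ with $B_{2r}\subset\Omega$. A bridge from $0$ to $0$ of duration $\tau$ stays in $B_r$ with probability at least $e^{-C(1+\tau)}$. Hence, for $|X_0|\le r$, concavity and $\ell_\tau\le0$ give
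$$-C(1+\tau)\le\ell_\tau(X_0)\le\nabla\ell_\tau(X)\cdot(X_0-X).$$
Minimize the right side over $X_0$. ∎

## 3. An inequality on finite graphs

Let $H=(V,E)$ be a finite connected simple graph with arbitrarily oriented edges. For $x\in\Omega^V$ and $e=(w,w')$ write $X_e=(x_w,x_{w'})$. For $\sigma\in\mathbb R^E$ let
$$Z(\sigma)=\int_{\Omega^V}\prod_{e\in E}P_{\tau_e}(X_e)\,dx .$$
Let $\nu_\sigma$ be the probability measure with density $Z(\sigma)^{-1}\prod_eP_{\tau_e}(X_e)$, and write $\langle\cdot\rangle_\sigma$ for its expectation. By Lemma 3(b),
$$m_e(\sigma):=\partial_{\sigma_e}\log Z(\sigma)=\langle S_{\tau_e}(X_e)\rangle_\sigma .$$

Fix a smooth bounded function $\theta$ with $|\theta'|\le1$, which vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. Given also $\tilde\sigma\in\mathbb R^E$, define
$$\Theta_e=\theta\Big(\frac{|x_w-x_{w'}|}{\sqrt{2\tau_e}}-\frac d{\sqrt{2\tilde\tau_e}}\Big),\qquad e=(w,w'). \tag{3}$$

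**Proposition 4.** *With $C$ depending only on $\Omega$,*
$$\frac2{|E|}\Big(\sum_e\langle\Theta_e\rangle_\sigma\Big)^2\le-\sum_e(\sigma_e-\tilde\sigma_e)\big(m_e(\sigma)-m_e(\tilde\sigma)\big), \tag{4}$$
$$|m_e(\sigma)|\le C(1+\tau_e), \tag{5}$$
$$\sum_e\big\langle|\nabla\log P_{\tau_e}(X_e)|\big\rangle_\sigma\le C\sum_e\big(\tau_e+\tau_e^{-1/2}\big). \tag{6}$$

*Proof.* We use two known inequalities. Suppose a probability measure on a Euclidean space has a log-concave density with respect to the standard Gaussian measure. Then smooth functions satisfy
$$\operatorname{Var}f\le\mathbb E|\nabla f|^2,\qquad\text{and}\qquad \operatorname{Var}f\le\tfrac12\mathbb E|\nabla f|^2\ \text{ if }\ \mathbb E\nabla f=0. \tag{7}$$
The first is from [BL] and the second is from [CFM].

*Step 1: discretization.* Replace $P$ by $P^{(k)}$, and call the resulting partition function $Z_k$. This subdivides each edge $e$ into $k$ small edges $a$, and every old or new vertex carries a variable $y\in\Omega$. For a small edge $a=(a^-,a^+)$ in $e$, put
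$$z_a=\sqrt{k/(2\tau_e)}\,(y_{a^+}-y_{a^-})\in\mathbb R^n .$$
The joint density of the variables $y$ is proportional to $e^{-|z|^2/2}$ on a convex set.

Let $L$ be the range of the linear map $y\mapsto z$. By Prékopa's theorem, the law of $z$ has a log-concave density with respect to the standard Gaussian measure on $L$. This law is invariant under the action of $\mathcal G$ on all the $z_a$ simultaneously.

If $f(z)$ is smooth and $\mathcal G$-invariant, each vector $\mathbb E\nabla_{z_a}f$ is fixed by $\mathcal G$, so it is zero. The gradient along $L$ is the projection of the full gradient. Hence, by (7), the bilinear form
$$Q(f_1,f_2)=\tfrac12\mathbb E[\nabla f_1\cdot\nabla f_2]-\operatorname{Cov}(f_1,f_2)$$
is positive semidefinite on invariant functions.

For $e=(w,w')$ set
$$\zeta_e=k^{-1/2}\sum_{a\subset e}z_a=\frac{x_{w'}-x_w}{\sqrt{2\tau_e}} .$$
Its mean is fixed by $\mathcal G$ and therefore vanishes. The first inequality in (7) gives
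$$\mathbb E|\zeta_e|^2\le n. \tag{8}$$

*Step 2: proof of (4).* Let $b=\tilde\sigma-\sigma$. Write $\mathbb E_t$ and $Q_t$ for the objects of Step 1 at $\sigma+tb$, and put
$$F(z)=\tfrac12\sum_e b_e\sum_{a\subset e}|z_a|^2 .$$
At fixed $y$ we have $\dot z=-\frac12\nabla F$ and $\frac d{dt}e^{-|z|^2/2}=Fe^{-|z|^2/2}$. Therefore, for every smooth $f$,
$$\frac d{dt}\mathbb E_tf(z)=-Q_t(f,F). \tag{9}$$
Let $\Psi_k(t)=\log Z_k(\sigma+tb)$. The logarithms of the Gaussian normalizing factors are affine in $t$, so $\Psi_k'=\mathbb E_tF+\text{const}$. Thus $\Psi_k''=-Q_t(F,F)\le0$.

Now take the invariant function
$$f(z)=\sum_e\theta\big(|\zeta_e|-d/\sqrt{2\tilde\tau_e}\big).$$
It satisfies $|\nabla f|^2\le|E|$, so $Q_t(f,f)\le|E|/2$. Also $\mathbb E_1f=0$, because $|x_w-x_{w'}|\le d$. By (9) and the Cauchy–Schwarz inequality,
$$(\mathbb E_0f)^2=\Big(\int_0^1Q_t(f,F)\,dt\Big)^2\le\frac{|E|}2\big(\Psi_k'(0)-\Psi_k'(1)\big).$$
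Let $k\to\infty$. By (P2) and dominated convergence, $\mathbb E_0f\to\sum_e\langle\Theta_e\rangle_\sigma$. The concave functions $\Psi_k$ converge on $\mathbb R$ to the differentiable function $\log Z(\sigma+tb)$, so their derivatives converge. This proves (4), and shows that $\log Z$ is concave.

*Step 3: proof of (5).* Fix all variables except $\sigma_e$. Then $m_e$ is nonincreasing in $\sigma_e$. Moreover $Z=\int_{\Omega^2}P_{\tau_e}W$ with $W$ positive and continuous, so $\liminf_{\tau_e\to0}Z>0$. Concavity therefore forces $m_e\le0$.

For $\tau_e\ge1$, Lemma 3(b) gives $m_e\ge-C\tau_e$. By monotonicity, $m_e\ge-C$ for $\tau_e\le1$.

*Step 4: proof of (6).* The density of $\nu_\sigma$ is in $W^{1,1}$ and vanishes on the boundary. Integrating $x\cdot\nabla$ of this density by parts gives
$$\sum_{e=(w,w')}\Big\langle\frac{|x_w-x_{w'}|^2}{2\tau_e}-X_e\cdot\nabla\ell_{\tau_e}(X_e)\Big\rangle_\sigma=n|V|\le2n|E|.$$
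By Lemma 3(d), $\sum_e\langle|\nabla\ell_{\tau_e}|\rangle_\sigma\le C\sum_e(1+\tau_e)$. The Gaussian part of $\nabla\log P_{\tau_e}$ has norm $|\zeta_e|/\sqrt{\tau_e}$. It is controlled by (8), which persists as $k\to\infty$. ∎

## 4. A solution defines a random field on a tree

Let $K$ be the complete bipartite graph with $p+1$ vertices of type 1 and $q+1$ vertices of type 2. From now on, $\mathbb T=(V,E)$ is its universal covering tree. Vertices of type 1 have degree $q+1$, and vertices of type 2 have degree $p+1$. Orient each edge from type 1 to type 2.

The deck group $\mathbb F$ is a finitely generated free group, and it acts freely on $V$ and $E$. Fix finite sets $V_0$ and $E_0$ of orbit representatives. A random field on $\mathbb T$ is *invariant* if its law is $\mathbb F$-invariant.

Put $\kappa(\sigma)=\tau^se^{-\lambda\tau}/\Gamma(s)$, so that
$$\mathsf Gf(x)=\int_{\mathbb R}\int_\Omega\kappa(\sigma)P_\tau(x,y)f(y)\,dy\,d\sigma .$$
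Let $(u,v)$ solve (2). By symmetry of $\mathsf G$, we have $M:=\int u^{q+1}=\int v^{p+1}$. Set $U_w=u$ or $U_w=v$ according as $w$ has type 1 or 2. For a finite connected subtree $T$, consider the density
$$\frac1M\prod_{e\in E(T)}\kappa(\sigma_e)P_{\tau_e}(X_e)\prod_{w\in V(T)}U_w(x_w)^{\deg_{\mathbb T}w-\deg_Tw}. \tag{10}$$

By (2), integrating out a leaf and its edge gives the density (10) of the smaller tree. For a single vertex the total mass is one. Kolmogorov's theorem therefore gives an invariant random field $(\sigma,x)\in\mathbb R^E\times\Omega^V$ with these marginals. Write $S_e=S_{\tau_e}(X_e)$.

The following properties are read off from (10).

**(F1)** The point $x_w$ has density $u^{q+1}/M$ or $v^{p+1}/M$, according to its type.

**(F2)** Given all other variables, $x_w$ has density proportional to
$$\prod_{w'\sim w}P_{\tau_{ww'}}(\,\cdot\,,x_{w'}). \tag{11}$$

**(F3)** Given all other variables, $\sigma_e$ has density proportional to $\sigma\mapsto\kappa(\sigma)P_{e^\sigma}(X_e)$.

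**(F4)** We have $\mathbb E\tau_e^\alpha<\infty$ for all $\alpha>-s$, and hence $\sigma_e\in L^2$. Also $S_e\in L^2$ and $\nabla\log P_{\tau_e}(X_e)\in L^1$.

For (F4), note that the density of $(\sigma_e,X_e)$ is at most $C\tau^sP_\tau$, and apply Lemma 3(c) with $s>1/2$.

The conditional laws in (F2) and (F3) do not involve $u$ or $v$. This is what allows us to compare two solutions.

## 5. Optimal couplings

We will perturb couplings by a common Metropolis step.

Let $\xi$ be a real random variable with conditional density $\rho$ given a $\sigma$-field $\mathcal F$. Assume that $\rho$ is continuous on $\mathbb R$, positive and $C^1$ on an open interval, and zero outside that interval. Define the *score* $\beta=\rho'(\xi)/\rho(\xi)$. Let $\tilde\xi,\tilde{\mathcal F},\tilde\rho,\tilde\beta$ be a second such set of data on the same probability space.

Take a uniform sign $\epsilon$ and a uniform variable $R\in(0,1)$, independent of each other and of all these data. For $h>0$ put
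$$\xi^h=\xi+h\epsilon\,\mathbf 1\{R\le\rho(\xi+h\epsilon)/\rho(\xi)\}.$$
Define $\tilde\xi^h$ in the same way, with the same $\epsilon$ and $R$.

**Lemma 5.** *The conditional law of $\xi^h$ given $\mathcal F$ equals that of $\xi$. Suppose that either $\beta,\tilde\beta\in L^1$ and $\xi-\tilde\xi$ is bounded, or $\beta,\tilde\beta,\xi-\tilde\xi\in L^2$. Then*
$$\lim_{h\downarrow0}h^{-2}\,\mathbb E\big[(\xi^h-\tilde\xi^h)^2-(\xi-\tilde\xi)^2\big]=\mathbb E\big[(\xi-\tilde\xi)(\beta-\tilde\beta)\big].$$

*Proof.* The probability flux between $t$ and $t+h$ is $\frac12\min(\rho(t),\rho(t+h))$ in each direction. This proves the first assertion.

Let $k=1$ or $k=2$ according to the case. The rejection probabilities
$$r_h^\pm=\big(1-\rho(\xi\pm h)/\rho(\xi)\big)_+$$
satisfy $r_h^\pm/h\to(\mp\beta)_+$ almost surely. We claim that they also converge in $L^k$.

Put $f=\rho^{1/k}$. Then $\mathbb E\int|f'|^k=k^{-k}\mathbb E|\beta|^k<\infty$, so the difference quotients of $f$ converge in $L^k(\mathbb P\otimes dt)$. Moreover
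$$f(\xi)\,r_h^\pm\le k\,|f(\xi\pm h)-f(\xi)|.$$
The claim follows from the generalized dominated convergence theorem.

Averaging $\xi^h-\xi$ over $(\epsilon,R)$ now gives
$$\tfrac h2(r_h^--r_h^+)=\tfrac{h^2}2\beta+o(h^2)\quad\text{in }L^k,$$
and likewise for $\tilde\xi$. Finally, the two increments differ only if one move is rejected. The mean square of their difference is therefore $O(h^3)$. Expanding the square proves the lemma. ∎

An *environment* is an invariant random field $\eta=(\sigma,\tilde\sigma)\in(\mathbb R^2)^E$. We say that $(\eta,x)$, with $x\in\Omega^V$, is a *Gibbs field for $\sigma$* if the following hold.

- The pair $(\eta,x)$ is invariant.
- Given $\eta$ and all other points, each $x_w$ has density proportional to (11).
- For every edge, $\nabla\log P_{\tau_e}(X_e)\in L^1$.

Gibbs fields for $\tilde\sigma$ are defined in the same way.

**Proposition 6.** *Two Gibbs fields for $\sigma$ whose environments have the same law are equal in law.*

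*Proof.* Consider the invariant laws of triples $(\eta,x,x')$ for which $(\eta,x)$ and $(\eta,x')$ have the two given laws. This set is nonempty, since we may take $x$ and $x'$ conditionally independent given $\eta$. It is weakly compact, since the marginals are fixed. Choose an element minimizing
$$\sum_{w\in V_0}\mathbb E|x_w-x'_w|^2 .$$

Fix $w\in V_0$ and a coordinate $i$. At every vertex in the orbit of $w$, apply the common Metropolis step to the $i$-th coordinates of $x$ and $x'$. Use independent pairs $(\epsilon,R)$ at different vertices. In each field, condition on $\eta$ and on all the other coordinates of that field.

No two of these vertices are adjacent. On any finite set of variables, the simultaneous update therefore agrees with finitely many successive updates, so it preserves both marginal laws. It also preserves invariance.

By minimality, the limit in Lemma 5 is nonnegative. Summing over $i$ and $w$ gives
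$$\sum_{w\in V_0}\sum_{e\ni w}\mathbb E\Big[(x_w-x_w')\cdot\big(\nabla_w\log P_{\tau_e}(X_e)-\nabla_w\log P_{\tau_e}(X_e')\big)\Big]\ge0,$$
where $\nabla_w$ differentiates in the variable at $w$.

All terms are integrable, and the sum runs over the orbits of incident vertex–edge pairs. By invariance it equals
$$\sum_{e\in E_0}\mathbb E\Big[(X_e-X'_e)\cdot\big(\nabla\log P_{\tau_e}(X_e)-\nabla\log P_{\tau_e}(X'_e)\big)\Big].$$
By Lemma 3(a), each integrand is negative unless $X_e=X_e'$. Hence $x=x'$ almost surely. ∎

## 6. From finite graphs to the tree

**Lemma 7** (cf. [Bo]). *For every environment $\eta$ there are environments $\eta^N$ and finite-index normal subgroups $\mathbb F_N\subset\mathbb F$ with the following properties.*

1. *We have $\eta^N\to\eta$ in law, and $\eta^N_e$ has the same law as $\eta_e$ for every $e$.*
2. *Every realization of $\eta^N$ is $\mathbb F_N$-periodic.*
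3. *Every finite part of $\mathbb T$ embeds in $\mathbb T/\mathbb F_N$ for large $N$.*

*Proof.* Realize $\eta$ on the Lebesgue space $[0,1)$ as
$$\eta_{\gamma e}=f_e\circ T_\gamma^{-1},\qquad e\in E_0,\ \gamma\in\mathbb F,$$
where $T$ is a measure-preserving action. Atoms can first be removed by taking a product with a trivial action.

The measure-preserving automorphisms form a topological group in the weak topology, and permutations of dyadic intervals are dense in it [Ha]. Approximate the image of each free generator by such a permutation. Since $\mathbb F$ is free, this defines actions $T^N$ with finite image, and $T^N_\gamma\to T_\gamma$ for every $\gamma$.

Set $\eta^N_{\gamma e}=f_e\circ(T_\gamma^N)^{-1}$. Each coordinate has the correct law and converges in measure, which gives property 1. The kernel of $T^N$ gives property 2. Free groups are residually finite, so we can shrink these kernels until each $\gamma\ne1$ lies in only finitely many $\mathbb F_N$. This gives property 3. ∎

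**Proposition 8.** *Let $\eta=(\sigma,\tilde\sigma)$ be an environment. Let $(\eta,x)$ and $(\eta,\tilde x)$ be Gibbs fields for $\sigma$ and $\tilde\sigma$ respectively, both satisfying (F4). Put $\tilde S_e=S_{\tilde\tau_e}(\tilde X_e)$, and define $\Theta_e$ by (3). Then*
$$\frac2{|E_0|}\Big(\sum_{e\in E_0}\mathbb E\Theta_e\Big)^2\le-\sum_{e\in E_0}\mathbb E\big[(\sigma_e-\tilde\sigma_e)(S_e-\tilde S_e)\big]. \tag{12}$$

*Proof.* The quotient $H_N=\mathbb T/\mathbb F_N$ is a finite connected simple graph, because it is a finite cover of $K$. Given $\eta^N$, sample $x^N$ from $\nu_{\sigma^N}$ and $\tilde x^N$ from $\nu_{\tilde\sigma^N}$ on $H_N$, and lift them to $\mathbb T$. The resulting fields are invariant, since $\mathbb F$ acts on $H_N$ by automorphisms.

By invariance, the expectation of a sum over the edges of $H_N$ is $[\mathbb F:\mathbb F_N]$ times the corresponding sum over $E_0$. Thus (4) and Jensen's inequality give (12) for the approximating fields. It remains to pass to the limit.

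*Convergence in law.* Each $x_w^N$ has conditional density proportional to (11). By (P3), this density is uniformly bounded when the adjacent times lie in a fixed compact subset of $(0,\infty)$. The laws of these times do not depend on $N$. Hence $x_w^N$ is tight in the open set $\Omega$.

Consider any subsequential limit of $(\eta^N,x^N)$. It is invariant. Let $\Phi$ be a bounded continuous function of finitely many variables, and let $\Pi_w\Phi$ be its average over $x_w$ with respect to the normalized density (11). Then $\Pi_w\Phi$ is also bounded and continuous. By property 3 of Lemma 7, the approximating fields satisfy $\mathbb E\Phi=\mathbb E\Pi_w\Phi$ for large $N$. This identity passes to the limit, so the limit has the required conditional densities.

By (6),
$$\sum_{e\in E_0}\mathbb E\big|\nabla\log P_{\tau^N_e}(X_e^N)\big|\le C\sum_{e\in E_0}\mathbb E\big[\tau_e+\tau_e^{-1/2}\big]<\infty .$$
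This bound passes to the limit by lower semicontinuity. The limit is therefore a Gibbs field for $\sigma$, and Proposition 6 identifies its law with that of $(\eta,x)$. Thus $(\eta^N,x^N)\to(\eta,x)$ in law. Likewise $(\eta^N,\tilde x^N)\to(\eta,\tilde x)$ in law.

*Convergence of the two sides.* The left side of (12) converges, because $\Theta_e$ is bounded and continuous.

For the right side, insert a continuous compactly supported cutoff $0\le\chi(\eta_e)\le1$. By Lemma 3(b), the function $\chi(\eta_e)(\sigma_e-\tilde\sigma_e)S_e$ is bounded and continuous, so its expectations converge. For the remainder, condition on $\eta^N$ and use (5):
$$\Big|\mathbb E\big[(1-\chi(\eta_e^N))(\sigma^N_e-\tilde\sigma^N_e)S^N_e\big]\Big|\le C\,\mathbb E\big[(1-\chi(\eta_e))\,|\sigma_e-\tilde\sigma_e|\,(1+\tau_e)\big].$$
This bound does not depend on $N$, and by (F4) it tends to zero as $\chi\uparrow1$. The corresponding remainder for the limit field also tends to zero, by (F4). The terms with $\tilde S_e$ are treated in the same way. ∎

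## 7. Proof of Theorem 2

Let $(u,v)$ and $(\tilde u,\tilde v)$ solve (2), and let $(\sigma,x)$ and $(\tilde\sigma,\tilde x)$ be their fields from Section 4.

**Step 1: couple the times optimally.** Among invariant couplings $\eta=(\sigma,\tilde\sigma)$ of the two time fields, choose one minimizing
$$\sum_{e\in E_0}\mathbb E(\sigma_e-\tilde\sigma_e)^2 .$$
The cost is finite by (F4). A minimizer exists by weak compactness and lower semicontinuity.

Given $\eta$, sample $x$ from its conditional law given $\sigma$, and independently sample $\tilde x$ from its conditional law given $\tilde\sigma$. The whole family is invariant. By (F2) and (F4), $(\eta,x)$ and $(\eta,\tilde x)$ are Gibbs fields for $\sigma$ and $\tilde\sigma$ respectively.

**Step 2: use optimality.** On every edge, apply the common Metropolis step to $\sigma_e$ and $\tilde\sigma_e$. Use the conditional densities (F3), and independent pairs $(\epsilon,R)$ on different edges.

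The density used on an edge involves none of the other times. Hence the update preserves the laws of $(\sigma,x)$ and $(\tilde\sigma,\tilde x)$, and it produces another invariant coupling of the time fields.

The scores are $s-\lambda\tau_e+S_e$ and $s-\lambda\tilde\tau_e+\tilde S_e$, and they belong to $L^2$. Minimality and Lemma 5 give
$$\sum_{e\in E_0}\mathbb E\big[(\sigma_e-\tilde\sigma_e)(S_e-\tilde S_e)\big]\ge\lambda\sum_{e\in E_0}\mathbb E\big[(\sigma_e-\tilde\sigma_e)(\tau_e-\tilde\tau_e)\big]\ge0 .$$

**Step 3: the times agree.** Comparing with (12), we find that $\Theta_e=0$ almost surely. For every edge $e=(w,w')$ this means
$$|x_w-x_{w'}|\le d\sqrt{\tau_e/\tilde\tau_e}\qquad\text{almost surely.} \tag{13}$$
The densities (11) are positive throughout $\Omega$. Using this at $w'$ and then at $w$ shows that, given $\eta$, the pair $(x_w,x_{w'})$ charges every product of nonempty open subsets of $\Omega$. The conditional essential supremum of $|x_w-x_{w'}|$ is therefore $d$.

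So (13) gives $\tau_e\ge\tilde\tau_e$. Exchanging the two solutions, with the same coupling, gives the reverse inequality. Hence $\sigma=\tilde\sigma$ almost surely.

**Step 4: the solutions agree.** Now $(\eta,x)$ and $(\eta,\tilde x)$ are both Gibbs fields for $\sigma$. By Proposition 6 they have the same law. By (F1), $\tilde u=au$ and $\tilde v=bv$ for constants $a,b>0$.

Substituting in (2) gives $a=b^p$ and $b=a^q$. Since $pq>1$, we conclude that $a=b=1$. ∎
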